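\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\U{\mathbf{P}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}

\title{At most seven arms survive in non-branching\\ diffusion limited aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

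\begin{abstract}
We study a random lattice version of the \emph{Laplacian path model} of Carleson and Makarov. Finitely many arms grow from a seed in $\Z^2$. At each step an arm is chosen with probability proportional to the $\eta$th power of the harmonic measure of its tip, and is extended by the last step of a random walk from infinity. For $\eta=1$ this is diffusion limited aggregation in which particles stick only at the tips. For every $\eta\geq1$, every seed and any number of arms, we prove that almost surely all but seven arms have radius at most $R^{5/8+o(1)}$ when the cluster has radius $R$. We also find the exact growth exponent: $n$ particles form a cluster of radius $n^{4/5+o(1)}$.

The proof compares the growth with its time reversal. This shows that the law of the arms is dominated by that of branches of a uniform spanning tree, in which many disjoint long branches are very unlikely.
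\end{abstract}

\tableofcontents

\section{Introduction}

In Laplacian growth a cluster advances fastest where its harmonic measure is largest. An arm which gets ahead screens its neighbours and slows them down. It has been predicted since the 1980s that this competition leaves only a bounded number of long arms, however many there were at the start \cite{ball,cserti-kertesz,derrida-hakim}.

The Laplacian path model (LPM) of Carleson and Makarov \cite{lpm} isolates the competition by forbidding the arms to branch. It is a deterministic idealisation of diffusion limited aggregation (DLA) without branching. Higgs \cite{higgs} obtained it as a scaling limit of the aggregate Loewner evolution of \cite{stv}, and drew attention again to the question of how many arms \emph{survive}, in the sense of keeping a size comparable to that of the cluster. For curved arms, the known answers concern either two arms or perturbations of a symmetric solution. The obstacle is that the speed of each tip depends on the shape of every arm, and hence on the whole history of the growth.

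We prove the prediction for non-branching DLA itself, on the square lattice, and for all the models with stronger screening. At most seven arms survive. There is no small parameter, no regularisation and no symmetry assumption. Our method is an exact inequality between the growth process and the uniform spanning tree, which removes the need to understand the dynamics of the competition. The same inequality determines the growth exponent.

\section{Preliminaries}

\subsection{Harmonic measure}

We write $|x|$ for the \emph{supremum} norm on $\R^2$, $x\sim y$ for adjacency, and $Q_n=\{x\in\Z^2:|x|\leq n\}$.

\begin{definition}
Let $A\subset\Z^2$ be finite and non-empty. The \emph{harmonic measure} $H_A(x)$ of $x\in A$ is the limit, as $|z|\to\infty$, of the probability that simple random walk from $z$ first visits $A$ at $x$. Let $g_A$ be the unique function on $\Z^2$ which vanishes on $A$, is harmonic off $A$, and satisfies $g_A(z)=\frac2\pi\log|z|+O(1)$ as $|z|\to\infty$. Let $G_A(z,y)$ be the expected number of visits to $y$ by simple random walk from $z$ before it hits $A$.
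\end{definition}

The function $g_A$ is non-negative, and
\begin{equation}\label{eq:hm}
H_A(x)=\frac14\sum_{y\sim x}g_A(y),\qquad x\in A .
\end{equation}
The term $g_A(y)/4$ is the probability that the walk from infinity enters $A$ by a step from $y$ to $x$. See \cite[Chapter 6]{lawler-limic}.

\subsection{Laplacian path models}

In the LPM, $k$ curves grow from a disc. Each tip moves at a speed proportional to $|\Phi''|^{-\eta/2}$, where $\Phi$ is the conformal map from the exterior of the unit disc to the exterior of the cluster, evaluated at the preimage of the tip. Since $|\Phi''|^{-1/2}$ is asymptotically proportional to the harmonic measure of a small ball around the tip, DLA corresponds to $\eta=1$. The curves are straight in the \emph{needle} model, and follow field lines in the \emph{geodesic} model.

\begin{remark}
Our $\eta$ is the exponent of the dielectric breakdown model. The parameter called $\eta$ in \cite{higgs} is $1+\eta/2$ in our notation.
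\end{remark}

Predictions for the number of arms come from linear stability. Ball \cite{ball} and Derrida and Hakim \cite{derrida-hakim} found that, at the DLA value, a symmetric star of needles is unstable if it has more than six arms. Selander \cite{selander} and Carleson and Makarov \cite{lpm} proved results on stability and limiting behaviour for needles. For the geodesic model, \cite{lpm} determines when two arms at the end of a half-line must both survive, and when the symmetric three-armed star is stable.

Much less is known when the particles are random. For DLA and the dielectric breakdown model there are upper bounds on the radius \cite{kesten,losev-smirnov}. The number of arms is raised as an open problem for DLA in a wedge in \cite{prz}, and is studied in a simplified Markov chain in \cite{lop}.

\subsection{The lattice path model}

Fix a finite connected \emph{seed} $K\subset\Z^2$ and distinct \emph{roots} $x^1,\dots,x^k\in K$, at least one of which has positive harmonic measure.

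\begin{definition}
A \emph{configuration} $\gamma=(\gamma^1,\dots,\gamma^k)$ is a family of vertex-disjoint finite self-avoiding paths, called \emph{arms}, such that $\gamma^j$ starts at $x^j$ and has no other vertex in $K$. The \emph{tip} of an arm is its last vertex. We write $A(\gamma)$ for the union of $K$ and the arms, and $h_j(\gamma)$ for the harmonic measure of the $j$th tip in $A(\gamma)$.
\end{definition}

\begin{definition}\label{def:model}
Let $\eta>0$ and $Z(\gamma)=\sum_j h_j(\gamma)^\eta$. The \emph{lattice path model} is the Markov chain $(\gamma_n)_{n\geq0}$ which starts from $k$ arms of length zero and moves as follows. From $\gamma$, choose arm $j$ with probability $h_j(\gamma)^\eta/Z(\gamma)$. Then append to this arm a neighbour $y$ of its tip, chosen with probability
\[
\frac{g_{A(\gamma)}(y)}{4h_j(\gamma)} .
\]
We write $j_n$ for the arm chosen at the step from $\gamma_{n-1}$ to $\gamma_n$.
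\end{definition}

The new tip always has positive harmonic measure (see Lemma~\ref{lem:one-site}), so the chain runs for ever.

\begin{remark}
For $\eta=1$ there is a simpler description. Release a random walk from infinity and stop it when it hits the cluster. If it has hit a tip, add its previous position to that arm, and otherwise discard it. Aggregation restricted to the ends of a chain was simulated in \cite{debierre-turban,bradley-kung}.
\end{remark}

\begin{remark}
If $k=1$ and $K=\{0\}$, the model is the Laplacian random walk, which has the law of the infinite loop-erased random walk $\widehat S$ \cite[Chapter 7]{lawler-book}. So the general model is a competition between $k$ loop-erased walks whose speeds obey the rule of the LPM.
\end{remark}

\subsection{Main results}

The \emph{radius} of an arm is the largest value of $|x|$ on it. Let $R_n=R_n^{(1)}\geq\dots\geq R_n^{(k)}$ be the radii of the arms of $\gamma_n$ in decreasing order, and let $\tau_R=\min\{n:R_n\geq R\}$. Fix an integer $r_0$ with $K\subseteq Q_{r_0-1}$.

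\begin{theorem}\label{thm:arms}
Let $\eta\geq1$ and $8\leq m\leq k$. For every $\eps>0$ there is a constant $C$, independent of $\eta$, such that
\begin{equation}\label{eq:main}
\P\bigl[R^{(m)}_{\tau_R}\geq r\bigr]\leq C\,R^{5/2+\eps}\,r^{-(m-4)^2/4}
\end{equation}
for all integers $R>r_0$ and all $r\geq1$. Consequently, if $a>10/(m-4)^2$, then almost surely $R_n^{(m)}\leq R_n^{a}$ for all large $n$.

In particular, almost surely all but at most seven arms of $\gamma_n$ have radius at most $R_n^{5/8+o(1)}$.
\end{theorem}

\begin{theorem}\label{thm:exponent}
Let $\eta\geq1$ and $k\geq1$. Almost surely,
\[
\lim_{n\to\infty}\frac{\log R_n}{\log n}=\frac45 ,
\]
and all but $n^{5/8+o(1)}$ of the first $n$ particles belong to at most seven arms.
\end{theorem}

\begin{remark}
To our knowledge, Theorem~\ref{thm:arms} is the first bound on the number of surviving arms for a random model of Laplacian growth in the whole plane in which the arms are free to bend. We do not claim that seven is optimal. The theorem also does not cover the deterministic geodesic LPM or DLA with branching, and it leaves open whether the short arms eventually stop. We expect the following.
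\end{remark}

\begin{conjecture}
For every $\eta>0$ there is a number $N(\eta)$, independent of $K$ and $k$, such that almost surely at most $N(\eta)$ arms of the lattice path model receive infinitely many particles.
\end{conjecture}

The proof of Theorem~\ref{thm:arms} has two steps. In Section~\ref{sec:domination} we show that the probability of growing a given configuration is at most a constant times the probability that it lies in a uniform spanning tree, with the arm that moved last continuing to infinity. In Section~\ref{sec:branches} we estimate the probability that the tree has many disjoint long branches.

The number seven arises as follows. Once the leading arm has reached distance $R$, there are about $R^{2(m-1)}$ positions for the tips of $m-1$ further long arms. The tree has $m$ disjoint branches of that size with probability roughly $R^{-(m^2-1)/4}$. The second factor wins exactly when $m>7$.

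\section{Random walk and spanning tree tools}

\begin{remark}
The letters $C$ and $c$ stand for positive finite constants whose values may differ between occurrences. They may depend on the seed, the roots, $m$ and $\eps$, but never on $\eta$ or on any radius.
\end{remark}

Harmonic measure is monotone: $H_{A'}(x)\leq H_A(x)$ if $x\in A\subseteq A'$. We also need a standard identity relating the field at a site before it is added to its harmonic measure afterwards.

\begin{lemma}\label{lem:one-site}
If $y\notin A$, then $g_A(y)=G_A(y,y)\,H_{A\cup\{y\}}(y)$.
\end{lemma}

\begin{proof}
The function $f=g_A-g_{A\cup\{y\}}$ is bounded and vanishes on $A$. By \eqref{eq:hm}, for $z\notin A$,
\[
f(z)-\frac14\sum_{w\sim z}f(w)=H_{A\cup\{y\}}(y)\,1\{z=y\}.
\]
The function $H_{A\cup\{y\}}(y)G_A(\cdot,y)$ has the same three properties. By recurrence the two functions agree, and we evaluate them at $y$.
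\end{proof}

\begin{definition}
For non-empty $A\subseteq Q_n$, let $\U^A_n$ be the law of a uniform spanning tree $T$ of the graph $Q_n$ with $A$ identified to a single vertex. We regard $T$ as a set of edges of $\Z^2$. Let $\U^A$ be the weak limit as $n\to\infty$.
\end{definition}

\begin{proposition}\label{prop:ust}
Uniform spanning trees have the following properties.
\begin{enumerate}
\item[(i)] If $x\in A$, $y\notin A$ and $x\sim y$, then $\U^A[xy\in T]=G_A(y,y)/4$. Given this event, the rest of $T$ has law $\U^{A\cup\{y\}}$.
\item[(ii)] Under $\U^A$ each vertex $z$ is joined to $A$ by a unique path in $T$. It has the law of the loop-erasure of simple random walk from $z$ stopped on $A$.
\item[(iii)] On a finite connected graph, consider an increasing event determined by a set of edges $E$. Its probability does not increase if vertices are identified. It does not decrease if we pass to a connected subgraph containing $E$.
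\item[(iv)] On a finite connected plane graph, the dual edges which do not cross $T$ form a uniform spanning tree of the dual graph.
\end{enumerate}
\end{proposition}

\begin{proof}
These are Kirchhoff's formula, Wilson's algorithm, the Feder--Mihail inequality and planar duality. See \cite[Chapters 4 and 10]{lyons-peres}.
\end{proof}

The next result is needed only for Theorem~\ref{thm:exponent}.

\begin{proposition}\label{prop:lerw}
Let $\widehat M_n$ be the number of steps that $\widehat S$ takes to leave the Euclidean ball of radius $n$. For every $\eps>0$, the probability that $\widehat M_n\notin[n^{5/4-\eps},n^{5/4+\eps}]$ tends to zero faster than any power of $n$.
\end{proposition}

\begin{proof}
Combine Kenyon's growth exponent $5/4$ \cite{kenyon-det} with the stretched-exponential tail bounds of Barlow and Masson \cite[Theorems 5.8 and 6.7]{barlow-masson}.
\end{proof}

\section{Lattice path model to spanning tree}\label{sec:domination}

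For a configuration $\gamma$, let $\pi(\gamma)=\U^K[\gamma\subseteq T]$ be the probability that $T$ contains every edge of every arm.

\begin{theorem}\label{thm:domination}
Let $\eta\geq1$, and let $\gamma$ be a configuration with $n\geq1$ edges. For each $j$,
\[
\P[\gamma_n=\gamma,\ j_n=j]\leq\frac{\pi(\gamma)\,h_j(\gamma)}{Z(\gamma_0)^{1/\eta}} .
\]
\end{theorem}

The denominator is at least $\max_i H_K(x^i)>0$, whatever the value of $\eta$. We will use the theorem through two corollaries, which we state before giving the proofs.

\begin{corollary}\label{cor:counting}
Let $\eta\geq1$, fix $j$, and let $\Gamma$ be a finite set of configurations. Suppose that the $j$th arm of one member of $\Gamma$ is never a proper initial segment of the $j$th arm of another. Suppose also that, for each $i\neq j$, the $i$th tip takes at most $N_i$ values on $\Gamma$. Then
\[
\P[\gamma_n\in\Gamma\text{ and }j_n=j\text{ for some }n\geq1]\leq C\,\U^K[\gamma\subseteq T\text{ for some }\gamma\in\Gamma]\prod_{i\neq j}N_i .
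\]
\end{corollary}

\begin{corollary}\label{cor:lerw}
Let $\eta\geq1$ and $R>r_0$, and let $\lambda$ be a self-avoiding path from $x^j$ with at least one edge. Then
\[
\P[\gamma^j_n=\lambda\text{ for some }n\leq\tau_R]\leq CR^{2(k-1)}\,\P[x^j+\widehat S\text{ begins with }\lambda].
\]
\end{corollary}

\begin{remark}
Comparing the probability of a history with that of its reversal is the idea behind the fluctuation relations of statistical mechanics \cite{crooks}. A relation between DLA and loop-erased walk on spanning-tree-weighted random maps was found by Miller and Sheffield \cite{qle}. What makes the comparison work on a fixed lattice is the absence of branching. The sites from which a particle can grow are also the sites at which one can be removed, so the two directions of time have the same normalising factor $Z$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:domination}]
A history ending in $\gamma$ is determined by the word $w=(j_1,\dots,j_n)$ which lists the arms that move. Consider a word of positive probability with $j_n=j$, and let $\gamma_0,\dots,\gamma_n=\gamma$ be its configurations. Let $y_i$ be the site added at step $i$, and put
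\[
a_i=h_{j_i}(\gamma_{i-1}),\qquad b_i=h_{j_i}(\gamma_i),\qquad Z_i=Z(\gamma_i).
\]
Thus $a_i$ and $b_i$ are the harmonic measures of the moving tip before and after its move. By Lemma~\ref{lem:one-site}, step $i$ has probability
\[
\frac{a_i^\eta}{Z_{i-1}}\cdot\frac{G_{A(\gamma_{i-1})}(y_i,y_i)}{4}\cdot\frac{b_i}{a_i}.
\]
By Proposition~\ref{prop:ust}(i), the product of the middle factors is $\pi(\gamma)$ for every $w$. So the probability of the history is
\begin{equation}\label{eq:history}
P(w)=\pi(\gamma)\prod_{i=1}^n\frac{a_i^{\eta-1}b_i}{Z_{i-1}} .
\end{equation}
Define the forward and backward weights
\[
F(w)=\prod_{i=1}^{n}\frac{a_i^\eta}{Z_{i-1}},\qquad B(w)=\prod_{i=1}^{n-1}\frac{b_i^\eta}{Z_i}.
\]
Since $b_n=h_j(\gamma)$, we can rewrite \eqref{eq:history} as
\begin{equation}\label{eq:interpolation}
P(w)=\frac{\pi(\gamma)h_j(\gamma)}{Z_0^{1/\eta}}\,F(w)^{1-1/\eta}\,B(w)^{1/\eta}.
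\end{equation}

We claim that each weight sums to at most $1$ over the words under consideration. Start from $\gamma_0$. Repeatedly choose an arm $i$ with probability $h_i^\eta/Z$, computed in the current configuration, and extend it by one edge along the prescribed path $\gamma^i$. Stop if this is impossible or if $Z=0$. Then $F(w)$ is the probability that the first $n$ choices spell $w$, so $\sum_wF(w)\leq1$.

Next start from $\gamma_{n-1}$, which is the same for all our words because $j_n=j$. Repeatedly choose an arm by the same rule, and now remove its last edge, again stopping if this is impossible. Then $B(w)$ is the probability that the first $n-1$ choices are $j_{n-1},\dots,j_1$, so $\sum_wB(w)\leq1$.

Since $\eta\geq1$, H\"older's inequality gives $\sum_wF(w)^{1-1/\eta}B(w)^{1/\eta}\leq1$. Summing \eqref{eq:interpolation} over $w$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:counting}]
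Let $E_z(\gamma)$ be the event that $\gamma\subseteq T$ and that the path in $T$ from $z$ to $K$ first meets $A(\gamma)$ at the $j$th tip. By Proposition~\ref{prop:ust}(i) and (ii),
\[
\pi(\gamma)h_j(\gamma)=\lim_{|z|\to\infty}\U^K[E_z(\gamma)].
\]
On $E_z(\gamma)$, the arm $\gamma^j$ is an initial segment of the path in $T$ from $K$ to $z$. By the first assumption on $\Gamma$, it is therefore determined by $T$ and $z$. Every other arm is determined by $T$ and its tip. Hence at most $\prod_{i\neq j}N_i$ of the events $E_z(\gamma)$, $\gamma\in\Gamma$, occur together. Now sum the bound of Theorem~\ref{thm:domination} over $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lerw}]
We may assume that $\lambda$ meets $K$ only at $x^j$. Let $y$ be its last vertex. At the first time that $\gamma_n^j=\lambda$ we have $j_n=j$, and if $n\leq\tau_R$ the configuration lies in $Q_R$. Any configuration with $\gamma^j=\lambda$ has $h_j(\gamma)\leq H_\lambda(y)$, and a given tree contains at most $(2R+1)^{2(k-1)}$ such configurations in $Q_R$. By Theorem~\ref{thm:domination} and Proposition~\ref{prop:ust}(iii), the probability in question is at most
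\[
CR^{2(k-1)}\,\U^K[\lambda\subseteq T]\,H_\lambda(y)\leq CR^{2(k-1)}\,\U^{\{x^j\}}[\lambda\subseteq T]\,H_\lambda(y).
\]
Apply \eqref{eq:history} to the model with one arm and seed $\{x^j\}$. The product telescopes, and shows that $\U^{\{x^j\}}[\lambda\subseteq T]H_\lambda(y)$ is the probability that $x^j+\widehat S$ begins with $\lambda$.
\end{proof}

\section{Disjoint branches of the spanning tree}\label{sec:branches}

The arms of our cluster can have very different sizes, and every arm contributes a factor $N_i$ to Corollary~\ref{cor:counting}. We therefore need an estimate for disjoint branches which involves several scales at once.

For $n\geq r_0$, let $\cC_m(n)$ be the event that $T$ contains $m$ vertex-disjoint paths of $\Z^2$ from $K$ to $\{|x|=n\}$. It is increasing and is determined by the edges of $Q_n$.

\begin{theorem}\label{thm:branches}
Let $2\leq l\leq k$ and $\eps>0$. For all integers $r_2\geq r_3\geq\dots\geq r_l\geq r_0$,
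\[
\U^K\Bigl[\,\bigcap_{i=2}^l\cC_i(r_i)\Bigr]\leq C\,r_2^{-1/2+\eps}\prod_{i=3}^l r_i^{-(2i-1)/4}.
\]
\end{theorem}

We will reduce this to a question about a single annulus of the dual lattice.

\begin{definition}
For integers $1\leq r<R$, let $V=\{z\in(\Z+\frac12)^2:r<|z|<R\}$. Let $\partial V$ be the set of points of $(\Z+\frac12)^2$ with $|z|=R+\frac12$ which have a neighbour in $V$; this neighbour is unique. Let $D$ be the graph formed by the nearest-neighbour edges from $V$ to $V\cup\partial V$. Its \emph{inner ring} is the cycle $W=\{z\in V:|z|=r+\frac12\}$.

Take a uniform spanning tree of $D$ with $\partial V$ identified to a point, and view it as a forest in $D$ rooted on $\partial V$. The \emph{exit} $Y(z)\in\partial V$ is the root to which $z$ is joined. Let $q_m(r,R)$ be the probability that $Y$ takes at least $m$ values on $W$. Equivalently, it is the probability that the forest contains $m$ vertex-disjoint paths from $W$ to $\partial V$. Set $q_m(r,r)=1$.
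\end{definition}

Theorem~\ref{thm:branches} follows from two propositions.

\begin{proposition}\label{prop:scales}
Let $m\geq2$ and $r_0\leq r\leq R$. If the event $E$ is determined by the edges of $Q_r$, then
\[
\U^K_R[E\cap\cC_m(R)]\leq q_m(r,R)\,\U^K_R[E].
\]
\end{proposition}

\begin{proposition}\label{prop:annulus}
Let $m\geq2$ and $\eps>0$. For all $1\leq r\leq R$,
\[
q_m(r,R)\leq C\,(r/R)^{(m^2-2)/4-\eps}.
\]
\end{proposition}

\begin{remark}
The exact exponent for $m$ disjoint branches is $(m^2-1)/4$; see Kenyon \cite{kenyon-long} and Berestycki, Lis, Liu and Peltola \cite{bllp}. Our proof of Proposition~\ref{prop:annulus} uses the determinantal ideas of those papers and of \cite{fomin,kenyon-bundle}. We include it because we need a bound which is uniform in both radii and does not fix the endpoints of the branches. Giving up $1/4$ in the exponent shortens the argument and does not change the number seven.
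\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:branches}]
Put $r_{l+1}=r_0$ and $E_m=\bigcap_{i=m}^l\cC_i(r_i)$, with $E_{l+1}$ the certain event. The event $E_m$ is increasing and is determined by the edges of $Q_{r_m}$. By Propositions~\ref{prop:scales} and~\ref{prop:ust}(iii),
\[
\U^K_{r_m}[E_m]\leq q_m(r_{m+1},r_m)\,\U^K_{r_m}[E_{m+1}]\leq q_m(r_{m+1},r_m)\,\U^K_{r_{m+1}}[E_{m+1}].
\]
Similarly $\U^K[E_2]\leq\U^K_{r_2}[E_2]$. Proposition~\ref{prop:annulus} now gives
\[
\U^K[E_2]\leq C\,r_2^\eps\prod_{m=2}^l(r_{m+1}/r_m)^{(m^2-2)/4},
\]
and it remains to collect the powers of each $r_i$.
\end{proof}

\subsection{Separating the scales}

\begin{proof}[Proof of Proposition~\ref{prop:scales}]
We may assume $r<R$. The edges of $D$ are dual to the edges of $Q_R$ which are not edges of $Q_r$; call the latter \emph{outer edges}. Let $X$ be the event that $D$ contains $m$ vertex-disjoint paths from $W$ to $\partial V$ which cross no edge of $T$. It is a decreasing event determined by the outer edges.

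We first check that $\cC_m(R)\subseteq X$. Add to $T$ a fixed spanning tree of $K$, to obtain a spanning tree $T'$ of $Q_R$. On $\cC_m(R)$, shorten the $m$ paths so that each meets $K$ only at its start and $\{|x|=R\}$ only at its end. Together with the tree in $K$, they cut the square $[-R,R]^2$ into $m$ sectors, one on the left of each path. Each sector contains a point of $W$, namely the centre of the face on the left of an edge by which that path leaves $Q_r$. Since $T'$ has no cycles, there is a dual path from this point to $\partial V$ which does not cross $T'$. It stays in its sector until its last step, and after its last visit to $W$ it is a path in $D$. So $X$ occurs.

Now condition on the edges of $T$ in $Q_r$. The outer edges of $T$ then form a uniform spanning tree of a graph in which the vertices of $Q_r$ have been identified in groups. By Proposition~\ref{prop:ust}(iii), identifying all of $Q_r$ can only increase the probability of $X$. The dual of the resulting graph is $D$ with $\partial V$ identified. By Proposition~\ref{prop:ust}(iv), the probability of $X$ in that graph is $q_m(r,R)$.
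\end{proof}

\subsection{Crossings of one annulus}

Fix $m\geq2$. In proving Proposition~\ref{prop:annulus} we may assume that $R\geq16r$, and we do so throughout this subsection. We will express the probability of distinct exits through determinants of harmonic functions. A cyclic permutation of $m$ points has sign $(-1)^{m-1}$, so for even $m$ we need functions which change sign around the annulus.

\begin{definition}
Let $\widetilde D$ be the lift of $D$ to the universal cover of $\R^2\setminus\{0\}$, so that each vertex has a real argument. Write $z^+$ for the vertex one full anticlockwise turn from $z$. Lifting the paths of the forest, we extend $Y$ to $\widetilde D$.

For $s=\pm1$, let $\mathcal F_s$ be the space of real functions on the vertices of $\widetilde D$ with $f(z^+)=sf(z)$. Let $\cH_s$ be the subspace on which
\[
\sum_{w\sim z}\bigl(f(z)-f(w)\bigr)=0\qquad\text{for every $z$ lying over $V$},
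\]
where the sum is over neighbours in $\widetilde D$. For $\phi=(\phi_1,\dots,\phi_m)\in\cH_s^m$ and an integer $\rho$ with $r<\rho\leq R$, let
\[
\Delta_\phi(\rho)=\max_{|z_1|,\dots,|z_m|<\rho}\bigl|\det[\phi_a(z_b)]_{a,b}\bigr| .
\]
\end{definition}

If $f\in\cH_s$, then $|f|$ is a subharmonic function on $D$. So the maximum principle holds, and any boundary values over $\partial V$ which obey the sign rule extend to a unique element of $\cH_s$.

\begin{definition}
Let $\ell$ be the length of $W$, and let $w_0,w_1,\dots,w_\ell=w_0^+$ be consecutive vertices of its lift. Put $p=\lfloor m/2\rfloor$. For $\mathbf i\in\{0,\dots,\ell-1\}^p$, let $(z^{\mathbf i}_1,\dots,z^{\mathbf i}_m)$ be the sequence
\[
w_{i_1},\,w_{i_1+1},\ \dots,\ w_{i_p},\,w_{i_p+1},
\]
preceded by $w_0$ if $m$ is odd. For $\phi\in\cH_s^m$ define
\[
\Omega(\phi)=\sum_{\mathbf i}\det[\phi_a(z^{\mathbf i}_b)]_{a,b}.
\]
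\end{definition}

The proof rests on four lemmas. We state them, deduce the proposition, and then prove them in order. The first is a form of the matrix-tree theorem with signs.

\begin{lemma}\label{lem:forest}
There are numbers $\Theta_1=1$ and $\Theta_{-1}$, depending only on $r$ and $R$, with the following property. For all $n\geq1$, all $\phi_1,\dots,\phi_n\in\cH_s$ and all $z_1,\dots,z_n$ lying over $W$,
\[
\E\det[\phi_a(Y(z_b))]_{a,b}=\Theta_s\det[\phi_a(z_b)]_{a,b}.
\]
\end{lemma}

\begin{lemma}\label{lem:theta}
For every $\eps>0$ we have $|\Theta_{-1}|\leq C(R/r)^{1/2+\eps}$.
\end{lemma}

\begin{lemma}\label{lem:omega}
For every $\phi\in\cH_s^m$ we have $|\Omega(\phi)|\leq C\Delta_\phi(3r)$.
\end{lemma}

\begin{lemma}\label{lem:growth}
Let $s=(-1)^{m-1}$ and $\eps>0$. For every $\phi\in\cH_s^m$ and $3r\leq\rho\leq R$,
\[
\Delta_\phi(3r)\leq C(r/\rho)^{\lfloor m^2/4\rfloor-\eps}\Delta_\phi(\rho).
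\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:annulus}]
Let $s=(-1)^{m-1}$. Call $\mathbf i$ \emph{good} if the $m$ exits $Y(z^{\mathbf i}_b)$ project to distinct points of $\partial V$.

Suppose two points of $W$ have the same exit. The forest path between them cuts off one of the two arcs of $W$ between them from $\partial V$, so that whole arc has the same exit. Hence the level sets of $Y$ divide $W$ into arcs $I_0,I_1,\dots$, which we list anticlockwise starting from the one containing $w_0$. If there are at least $m$ arcs, then some $\mathbf i$ is good. Indeed, for even $m$ we can take the edges of $W$ joining $I_0$ to $I_1$, $I_2$ to $I_3$, and so on. For odd $m$ we take those joining $I_1$ to $I_2$, $I_3$ to $I_4$, and so on. Therefore
\begin{equation}\label{eq:union}
q_m(r,R)\leq\sum_{\mathbf i}\P[\mathbf i\text{ is good}].
\end{equation}

Identify $\partial V$ with the set of its lifts having argument in $[0,2\pi)$, ordered by argument. For $y\in\partial V$, let $\phi_y\in\cH_s$ equal $1$ at $y$ and $0$ at the other points of $\partial V$. For $Y_1,\dots,Y_m$ lying over $\partial V$, set
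\[
J(Y_1,\dots,Y_m)=\sum_{y_1<\dots<y_m}\det[\phi_{y_a}(Y_b)]_{a,b}.
\]
We claim that
\begin{equation}\label{eq:indicator}
J\bigl(Y(z^{\mathbf i}_1),\dots,Y(z^{\mathbf i}_m)\bigr)=1\{\mathbf i\text{ is good}\}.
\end{equation}
If $\mathbf i$ is not good, two columns of each determinant are proportional. Suppose $\mathbf i$ is good. Reordering the pairs is an even permutation, so we may assume that
\[
\arg z^{\mathbf i}_1<\dots<\arg z^{\mathbf i}_m<\arg z^{\mathbf i}_1+2\pi .
\]
The forest paths from these points are disjoint, so by planarity their lifted exits satisfy the same inequalities. Our choice of $s$ gives $J(Y_2,\dots,Y_m,Y_1^+)=J(Y_1,\dots,Y_m)$. Repeating this move or its inverse brings all the arguments into $[0,2\pi)$ in increasing order, and then $J=1$. This proves \eqref{eq:indicator}.

Write $\phi_{\mathbf y}=(\phi_{y_1},\dots,\phi_{y_m})$ and $\rho=\lfloor R/2\rfloor$. Combining \eqref{eq:union} and \eqref{eq:indicator} with Lemmas~\ref{lem:forest}, \ref{lem:omega} and~\ref{lem:growth}, we obtain
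\begin{equation}\label{eq:q-bound}
q_m(r,R)\leq\Theta_s\sum_{y_1<\dots<y_m}\Omega(\phi_{\mathbf y})
\leq C|\Theta_s|\Bigl(\frac rR\Bigr)^{\lfloor m^2/4\rfloor-\eps}\sum_{y_1<\dots<y_m}\Delta_{\phi_{\mathbf y}}(\rho).
\end{equation}
Let $u_y(z)$ be the probability that random walk on $D$ from $z$ first hits $\partial V$ at $y$. Then $|\phi_y|\leq u_y$. The maximum of $u_y$ over $|z|<\rho$ is attained on the ring $|z|=\rho-\frac12$. By Harnack's inequality it is at most $Cu_y(z_*)$, where $z_*$ is any fixed point of that ring. Since $\sum_yu_y(z_*)=1$, the last sum in \eqref{eq:q-bound} is bounded by a constant.

For odd $m$ we have $\Theta_s=1$ and $\lfloor m^2/4\rfloor=(m^2-1)/4$. For even $m$, Lemma~\ref{lem:theta} leaves the exponent $m^2/4-1/2-2\eps$. As $\eps$ is arbitrary, the proposition follows in both cases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Choose one lift of each $v\in V$, and denote it again by $v$. Let $e_v\in\mathcal F_s$ equal $1$ at $v$ and vanish off the lifts of $v$. Form a square matrix whose columns are indexed by the functions $(e_v)_{v\in V},\phi_1,\dots,\phi_n$, by applying to each of them the functionals
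\[
L_vf=\sum_{w\sim v}\bigl(f(v)-f(w)\bigr)\quad(v\in V),\qquad\text{and}\qquad f(z_1),\dots,f(z_n).
\]
Since $L_v\phi_a=0$, the matrix is block triangular, with determinant $\det[L_ve_u]\cdot\det[\phi_a(z_b)]$.

We now expand each row $L_v$ by linearity. This gives a sum over all maps $\sigma$ which assign to each $v\in V$ a neighbour $\sigma(v)$ in $D$. In the term for $\sigma$, the row $L_v$ is replaced by $f(v)-f(\sigma(v))$, where we take the lift of $\sigma(v)$ adjacent to $v$. Call these the $\sigma$-rows. If a lifted trajectory of $\sigma$ leads from $z$ to $z'$, then by telescoping $f(z)-f(z')$ is a signed sum of $\sigma$-rows.

Suppose $\sigma$ has a cycle in $D$. Going once round it leads from a lift $z$ to a lift $z'$, and either $f(z')=f(z)$ or $f(z')=-f(z)$ for all $f\in\mathcal F_s$. Call the cycle positive or negative accordingly. A positive cycle gives a linear relation between the $\sigma$-rows, so the term vanishes. Suppose then that all cycles are negative. A negative cycle surrounds the origin, so every path from $W$ to $\partial V$ meets it. Hence the trajectory of $z_1$ never reaches $\partial V$, and ends in a negative cycle. For $z$ on this cycle, $2f(z)=f(z)-f(z')$ is a combination of $\sigma$-rows. So is $f(z_1)$, and again the term vanishes.

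The remaining maps $\sigma$ are exactly the spanning forests rooted on $\partial V$. For such a map, row operations replace each $f(z_b)$ by $f(Y(z_b))$, which vanishes on every $e_u$. The $\sigma$-rows applied to the functions $e_u$ form a triangular matrix with unit diagonal, when $V$ is ordered by forest distance to $\partial V$. So the term equals $\det[\phi_a(Y(z_b))]$.

This proves the identity, with $\Theta_s$ equal to $\det[L_ve_u]$ divided by the number of forests. Taking $s=1$, $n=1$ and $\phi_1=1$ shows that $\Theta_1=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:theta}]
Let $\Lambda=\{(t,t):t>0\}$. The edges of $D$ meet $\Lambda$ only at vertices. Let $u(z)$ be the probability that random walk on $D$ from $z$ reaches $\partial V$ without visiting $\Lambda$. Define $\phi=(-1)^nu$ at the points of $\widetilde D$ with argument in $[\frac\pi4+2\pi n,\frac\pi4+2\pi(n+1))$. The function $u$ is symmetric under reflection in the diagonal, so the neighbours of a point over $\Lambda$ come in pairs with opposite values of $\phi$. Hence $\phi\in\cH_{-1}$. Lemma~\ref{lem:forest} with $n=1$ gives
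\[
|\Theta_{-1}|\,u(z)\leq1\qquad\text{for all }z\in W.
\]

It remains to bound $u$ from below at $z=(-r-\frac12,\frac12)$. While its second coordinate stays in $[-r,r]$, the walk from $z$ is a simple random walk reflected off a vertical line. With probability at least $c$, its first coordinate passes $-3r$ during that time. It is then in the half-plane $U=\{(x,y):x+y\leq0\}$.

Let $L\geq2$. A Brownian motion started in $U$ at norm $\rho$ reaches norm $L\rho$ at a point of $U$, without hitting $\Lambda$ or $[-\rho/2,\rho/2]^2$, with probability at least $2c_0L^{-1/2}$. This is the usual estimate in a slit plane, and $c_0$ is absolute. By the invariance principle, simple random walk does the same with probability at least $c_0L^{-1/2}$ once $\rho$ is large in terms of $L$. The boundedly many smaller scales cost a constant factor. Choose $L$ with $c_0\geq L^{-\eps}$, and apply the strong Markov property at successive scales until the walk passes norm $R$. This gives $u(z)\geq c(r/R)^{1/2+\eps}$.
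\end{proof}

The last two proofs use the same normalisation. Suppose that $\Delta_\phi(\rho)>0$ is attained at $z_1,\dots,z_m$. Let $M=[\phi_a(z_b)]$ and $\psi=M^{-1}\phi\in\cH_s^m$. By Cramer's rule and maximality,
\begin{equation}\label{eq:normalise}
|\psi_a(z)|\leq1\qquad\text{for all $a$ and all }|z|<\rho .
\end{equation}
Every determinant formed from $\phi$ is $\det M=\pm\Delta_\phi(\rho)$ times the corresponding determinant formed from $\psi$.

\begin{proof}[Proof of Lemma~\ref{lem:omega}]
If $\Delta_\phi(3r)=0$, then $\Omega(\phi)=0$. Otherwise, by \eqref{eq:normalise}, it is enough to prove that $|\Omega(\psi)|\leq C$ when all $|\psi_a|\leq1$ on $|z|<3r$. Expand each determinant along its pairs of columns and sum over $\mathbf i$. This writes $\Omega(\psi)$ as a signed sum of at most $m!$ products. Their factors are values $\psi_a(w_0)$ and quantities
\[
\omega_{ab}=\sum_{i=0}^{\ell-1}\bigl(\psi_a(w_i)\psi_b(w_{i+1})-\psi_a(w_{i+1})\psi_b(w_i)\bigr).
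\]
So we only need to show that $|\omega_{ab}|\leq C$.

Let $\chi(z)=\max\{0,1-(|z|-r-\frac12)/r\}$. It equals $1$ on $W$ and vanishes for $|z|\geq2r+\frac12$. Put $f=\chi\psi_a$ and $g=\chi\psi_b$. The expressions below are quadratic in elements of $\mathcal F_s$, so they do not depend on how an edge or square of $D$ is lifted. Summing over the edges $uv$ of $D$, we have
\begin{align*}
\sum_{uv}\bigl(f(u)-f(v)\bigr)^2
={}&\sum_{uv}\psi_a(u)\psi_a(v)\bigl(\chi(u)-\chi(v)\bigr)^2\\
&+\sum_{uv}\bigl(\psi_a(u)-\psi_a(v)\bigr)\bigl((\chi^2\psi_a)(u)-(\chi^2\psi_a)(v)\bigr).
\end{align*}
The second sum vanishes because $\psi_a\in\cH_s$. The first has at most $Cr^2$ non-zero terms, each of size at most $r^{-2}$. Hence $f$ has Dirichlet energy at most $C$, and so does $g$.

Consider the antisymmetric function $f(u)g(v)-f(v)g(u)$ on oriented edges of $D$. Its sum around $W$ is $\omega_{ab}$, and it vanishes near $\partial V$. So $-\omega_{ab}$ is the sum of its anticlockwise circulations around the unit squares with all four corners in $V$. The circulation around a square with successive corners $v_1,v_2,v_3,v_4$ is
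\[
\bigl(f(v_1)-f(v_3)\bigr)\bigl(g(v_2)-g(v_4)\bigr)-\bigl(f(v_2)-f(v_4)\bigr)\bigl(g(v_1)-g(v_3)\bigr).
\]
By the Cauchy--Schwarz inequality and the energy bounds, $|\omega_{ab}|\leq C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Put $d=\lfloor m^2/4\rfloor$, and let $L\geq2$ be an integer. We begin with the continuum version of the lemma. Let $f_1,\dots,f_m$ be harmonic on the universal cover of the punctured Euclidean disc of radius $L$, with $|f_a|\leq1$ and $f_a(z^+)=sf_a(z)$. In polar coordinates,
\[
f_a(te^{i\theta})=\sum_\nu c_{a,\nu}\,(t/L)^{|\nu|}e^{i\nu\theta},\qquad|c_{a,\nu}|\leq1,
\]
because boundedness excludes the modes $t^{-|\nu|}$ for $\nu\neq0$, and $\log t$. Here $\nu$ runs over $\Z$ if $m$ is odd, and over $\Z+\frac12$ if $m$ is even. In both cases the least value of $|\nu_1|+\dots+|\nu_m|$ over distinct indices is $d$. By the Cauchy--Binet formula, at points of Euclidean norm at most $\sqrt2$,
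\begin{equation}\label{eq:continuum}
\bigl|\det[f_a(z_b)]\bigr|\leq(m!)^2\sum_{\nu_1<\dots<\nu_m}(\sqrt2/L)^{|\nu_1|+\dots+|\nu_m|}\leq C_mL^{-d},
\end{equation}
where $C_m$ depends only on $m$.

We claim that there is an integer $N_L\geq3$ such that
\begin{equation}\label{eq:one-scale}
\Delta_\phi(\rho)\leq2C_mL^{-d}\Delta_\phi(L\rho)\qquad\text{whenever }N_Lr\leq\rho\leq R/L .
\end{equation}
If not, there is a sequence of counterexamples with $r/\rho\to0$, and hence $\rho\to\infty$. By \eqref{eq:normalise}, we may replace $\phi$ by functions $\psi_a$ which are bounded by $1$ on $|z|<L\rho$ and satisfy $\Delta_\psi(\rho)>2C_mL^{-d}$. The determinant belongs to $\cH_s$ as a function of each $z_b$. By the maximum principle, $\Delta_\psi(\rho)$ is therefore attained at points with $|z_b|=\rho-\frac12$, and we may take their arguments in $[0,2\pi]$.

By the difference estimates for discrete harmonic functions \cite[Chapter 6]{lawler-limic}, a subsequence of the rescaled functions $\psi_a(\rho\,\cdot)$ converges locally uniformly on the cover of $\{0<|z|<L\}$. The limits $f_a$ are as in the first paragraph. Along a further subsequence the points $z_b/\rho$ converge to points of supremum norm $1$. This contradicts \eqref{eq:continuum}, and proves \eqref{eq:one-scale}.

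Finally, choose $L$ with $2C_m\leq L^\eps$ and iterate \eqref{eq:one-scale} from the radius $N_Lr$. Since $\Delta_\phi$ is non-decreasing, the incomplete scales at the two ends cost only a constant factor.
\end{proof}

\section{Proof of main theorems}

It remains to put together the results of Sections~\ref{sec:domination} and~\ref{sec:branches}.

\begin{proof}[Proof of Theorem~\ref{thm:arms}]
By increasing $C$ we may assume that $r\geq r_0$. At time $\tau_R$ exactly one arm has radius $R$. It is the arm which has just moved, and its tip is its only vertex of norm $R$.

We sort the possible configurations at time $\tau_R$ into classes. First fix an ordering of the arms by decreasing radius, and relabel them so that arm $i$ is the $i$th largest. Next fix the number $l$ of arms with radius at least $r_0$. Finally, for $2\leq i\leq l$, fix the number $r_i\in\{r_0,2r_0,4r_0,\dots\}$ such that arm $i$ has radius in $[r_i,2r_i)$. There are at most $C(\log R)^k$ classes. On the event in \eqref{eq:main} we have $l\geq m$ and $r_m>r/2$.

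Let $\Gamma$ be one of these classes. It satisfies the assumptions of Corollary~\ref{cor:counting} with $j=1$, with $N_i=16r_i^2$ for $2\leq i\leq l$, and with $N_i=4r_0^2$ for $i>l$. If $T$ contains a member of $\Gamma$, then $\cC_i(r_i)$ occurs for every $2\leq i\leq l$. Corollary~\ref{cor:counting} and Theorem~\ref{thm:branches} therefore give
\[
\P[\gamma_{\tau_R}\in\Gamma]\leq C\,r_2^{3/2+\eps}\,r_3^{3/4}\,r_4^{1/4}\prod_{i=5}^l r_i^{-(2i-9)/4}.
\]
The first three radii are at most $R$. In the product, we discard the factors with $i>m$ and use $r_i>r/2$ for the others. Since $\sum_{i=5}^m(2i-9)=(m-4)^2$, we get
\[
\P[\gamma_{\tau_R}\in\Gamma]\leq C\,R^{5/2+\eps}\,r^{-(m-4)^2/4}.
\]
Summing over the classes and adjusting $\eps$ proves \eqref{eq:main}.

Now let $a>10/(m-4)^2$, and apply \eqref{eq:main} with $R=2^{i+1}$ and $r=2^{ia}$. For small $\eps$ the bounds are summable in $i$. By the Borel--Cantelli lemma, almost surely the $m$th radius at time $\tau_{2^{i+1}}$ is less than $2^{ia}$ for all large $i$. If $2^i\leq R_n<2^{i+1}$, then $n<\tau_{2^{i+1}}$, so $R_n^{(m)}\leq2^{ia}\leq R_n^a$. Since $R_n\to\infty$, this holds for all large $n$. The case $m=8$ gives the exponent $5/8$.
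\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Fix $a\in(0,1]$ and $\eps>0$. For a large integer $R$, consider two families of self-avoiding paths from $x^j$:
\begin{enumerate}
\item[(a)] paths of radius at most $R^a$ with exactly $\lceil R^{5a/4+\eps}\rceil$ edges;
\item[(b)] paths with at most $R^{5/4-\eps}$ edges which end at their first vertex of norm $R$.
\end{enumerate}
The path $x^j+\widehat S$ begins with at most one member of each family. If it begins with a member of (a), then $\widehat M_{\lceil4R^a\rceil}\geq R^{5a/4+\eps}$. If it begins with a member of (b), then $\widehat M_{\lfloor R/2\rfloor}\leq R^{5/4-\eps}$. Sum Corollary~\ref{cor:lerw} over both families and all $j$, and apply Proposition~\ref{prop:lerw}. The probability that some arm belongs to one of the families at a time $n\leq\tau_R$ then decays faster than any power of $R$. Almost surely this happens for only finitely many $R$.

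Taking $a=1$, we find that for all large $R$,
\[
R^{5/4-\eps}\leq\tau_R\leq kR^{5/4+\eps}.
\]
Since $\tau_{R_n}\leq n<\tau_{R_n+1}$ and $\eps$ is arbitrary, $\log R_n/\log n\to4/5$.

For the second claim, take $a\in(5/8,1)$ and $R=R_n+1$. By Theorem~\ref{thm:arms}, for large $n$ all but at most seven arms of $\gamma_n$ have radius at most $R^a$. None of these short arms has an initial segment in family (a). So each has at most $R^{5a/4+\eps}=n^{a+4\eps/5+o(1)}$ edges. Letting $a\downarrow5/8$ and $\eps\downarrow0$ along sequences completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ball} R.~C. Ball. Diffusion limited aggregation and its response to anisotropy. \emph{Physica A} 140 (1986), 62--69.

\bibitem{barlow-masson} M.~T. Barlow and R.~Masson. Exponential tail bounds for loop-erased random walk in two dimensions. \emph{Ann. Probab.} 38 (2010), 2379--2417.

\bibitem{bllp} N.~Berestycki, M.~Lis, M.~Liu and E.~Peltola. Uniform spanning trees and random matrix statistics. arXiv:2512.20540.

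\bibitem{bradley-kung} R.~M. Bradley and D.~Kung. Diffusion-limited growth of polymer chains. \emph{Phys. Rev. A} 34 (1986), 723.

\bibitem{lpm} L.~Carleson and N.~Makarov. Laplacian path models. \emph{J. Anal. Math.} 87 (2002), 103--150.

\bibitem{crooks} G.~E. Crooks. Entropy production fluctuation theorem and the nonequilibrium work relation for free energy differences. \emph{Phys. Rev. E} 60 (1999), 2721--2726.

\bibitem{cserti-kertesz} J.~Cserti and J.~Kert\'esz. Asymptotic number of needles in Laplacian growth. \emph{J. Phys. A} 20 (1987), 4561--4563.

\bibitem{debierre-turban} J.-M. Debierre and L.~Turban. Diffusion-limited aggregation without branching. \emph{J. Phys. A} 19 (1986), L131.

\bibitem{derrida-hakim} B.~Derrida and V.~Hakim. Needle models of Laplacian growth. \emph{Phys. Rev. A} 45 (1992), 8759--8765.

\bibitem{fomin} S.~Fomin. Loop-erased walks and total positivity. \emph{Trans. Amer. Math. Soc.} 353 (2001), 3563--3583.

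\bibitem{higgs} F.~Higgs. Tip growth in a strongly concentrated aggregation model follows local geodesics. arXiv:2304.04417.

\bibitem{kenyon-det} R.~Kenyon. The asymptotic determinant of the discrete Laplacian. \emph{Acta Math.} 185 (2000), 239--286.

\bibitem{kenyon-long} R.~Kenyon. Long-range properties of spanning trees. \emph{J. Math. Phys.} 41 (2000), 1338--1363.

\bibitem{kenyon-bundle} R.~Kenyon. Spanning forests and the vector bundle Laplacian. \emph{Ann. Probab.} 39 (2011), 1983--2017.

\bibitem{kesten} H.~Kesten. How long are the arms in DLA? \emph{J. Phys. A} 20 (1987), L29--L33.

\bibitem{lawler-book} G.~F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem{lawler-limic} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{losev-smirnov} I.~Losev and S.~Smirnov. How long are the arms in DBM? arXiv:2307.14931.

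\bibitem{lop} O.~Louidor, C.~Oh and E.~B. Procaccia. A toy model for DLA arm growth in a wedge. arXiv:2208.09835.

\bibitem{lyons-peres} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{qle} J.~Miller and S.~Sheffield. Quantum Loewner evolution. \emph{Duke Math. J.} 165 (2016), 3241--3378.

\bibitem{prz} E.~B. Procaccia, R.~Rosenthal and Y.~Zhang. Stabilization of DLA in a wedge. arXiv:1804.04236.

\bibitem{selander} G.~Selander. \emph{Two deterministic growth models related to diffusion-limited aggregation}. PhD thesis, KTH, Stockholm, 1999.

\bibitem{stv} A.~Sola, A.~Turner and F.~Viklund. One-dimensional scaling limits in a planar Laplacian random growth model. \emph{Comm. Math. Phys.} 371 (2019), 285--329.

\end{thebibliography}

\end{document}
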